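\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\caA}{\mathcal A}
\newcommand{\caH}{\mathcal H}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title{The Mott gap of the Hubbard model in every dimension,\\ from an exact Schrieffer--Wolff transformation\\ at low energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At half filling and large repulsion $U$, the Hubbard model is expected to be an insulator whose low-energy states are those of a spin system. The expansion in $t/U$ leaves an error proportional to the volume, and so it cannot establish this. We prove it in every dimension and for arbitrary finite-range hopping, including frustrated and complex hopping. The charge gap is $U+O(t)$ uniformly in the volume, the ground state energy is insensitive to a magnetic flux through the torus, and the spectrum up to $U/2-O(t)$ above the ground state is exactly that of a quasi-local spin Hamiltonian. These results follow from a general theorem: gapped on-site excitations can be removed exactly from all low-energy states by a quasi-local unitary, with no assumption on the remaining, possibly gapless, degrees of freedom. The proof extends the KAM scheme of De Roeck and Sch\"utz, in which frustration-free terms are never eliminated.
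\end{abstract}

\section{Introduction}

This paper starts from an idea of De Roeck and Sch\"utz \cite{DS}. To control the ground state of a weakly perturbed lattice system one need not diagonalize the Hamiltonian. It is enough to remove, by a KAM iteration, the terms that act on the ground state. Terms that annihilate it, called frustration-free, may stay. In \cite{DS} the unperturbed ground state is a single product vector with a gap above it. We apply the idea when the unperturbed ground space is exponentially degenerate and the perturbed system need not have a gap.

The main example is the Hubbard model with one electron per site and repulsion $U$ much larger than the hopping $t$. Let $E(N)$ be its lowest energy with $N$ electrons on a lattice $\Lambda$. The model is a Mott insulator if the charge gap
\[
E(|\Lambda|+1)+E(|\Lambda|-1)-2E(|\Lambda|)
\]
stays positive as $\Lambda$ grows. This is obvious at $t=0$. For $t\neq0$, each of the three energies contains a contribution of order $|\Lambda|t^2/U$ from a quantum antiferromagnet whose ground state is not understood, and these contributions must be shown to cancel up to a bounded amount. To our knowledge this has remained open in dimension two and higher. We prove it for all large $U/t$.

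\subsection{Outline}

Let $q_x$ project onto the states in which the site $x$ is empty or doubly occupied. The Schrieffer--Wolff method looks for a quasi-local unitary $W$ such that $W^*HW$ preserves the subspace on which all $q_x$ vanish. The series for $W$ is expected to diverge, because sufficiently many spin excitations carry enough energy to create a pair of charges. Truncating it leaves a small error per site, which exceeds $U$ in a large volume.

The resonant processes have to absorb energy, however, and a state close to the ground state has none to give. They are frustration-free in this sense, and we leave them in place. If $P$ is the spectral projection of $H$ onto a low-energy window, we ask only that
\[
q_xW^*P=0\qquad\text{for all }x.
\]

In \cite{DS} the generator of each step is computed from the product vector and a reduced resolvent. Neither is available here, and we replace them as follows. Suppose that $\norm{q_xP}\leq\delta$. Average $q_x$ over a long time, to obtain a positive quasi-local operator $\bar q_x$ that hardly changes the energy. Several factors of $\bar q_x$ can be applied to a low-energy state without leaving the window, and each contributes $\delta^2$. Hence low-energy states lie, to high accuracy, in the range of a local projection $\Pi_x$ on which $\bar q_x$ is small. It follows that
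\[
q_xP\approx q_x\Pi_xP,\qquad\text{and}\qquad q_x\Pi_x\ \text{ is small in operator norm.}
\]
Thus the unwanted component of every low-energy state is produced by a small local operator, and a small local rotation removes it to first order. This replaces $\delta$ by $\delta^{11/10}$, in a slightly narrower window. The losses in the window are summable, so the step can be repeated indefinitely.

\subsection{Comparison with related work}

For the nearest-neighbour chain, Lieb and Wu \cite{LW} found a charge gap for every $U>0$ by the Bethe ansatz. On bipartite lattices, Kubo and Kishi \cite{KK} bounded the charge susceptibility at half filling by a multiple of $1/U$, which does not show that it vanishes. Contour expansions apply when the low-energy sector is trivial, as for the Bose--Hubbard model \cite{FFU}, or essentially classical, as for Hubbard models with strongly spin-dependent hopping \cite{DFF}. They need a Peierls condition that the spin-symmetric model lacks.

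The effective spin Hamiltonian goes back to Anderson \cite{And}; see \cite{MGY} for higher orders. Rigorous expansions of finite order are given in \cite{DFFR,BDL}. At order $n$ they determine the ground state energy up to $O(\eps^{n+1}|\Lambda|)$, where $\eps$ is the coupling. Truncation at an optimal order makes the error per site smaller than any power of $\eps$ \cite{ADHH,YL}, but the total error remains extensive. Our transformation agrees with these expansions to any prescribed order, and has no error at all in the low-energy window.

Exact quasi-local dressings are usually obtained from quasi-adiabatic continuation \cite{HW,BMNS} or from iterative block diagonalization \cite{BHM,DS}. Both need a gap above the states that are being dressed. Hastings and Wen \cite{HW} argued that emergent gauge invariance should nevertheless be exact in gapless systems. Theorem \ref{thm:main} proves this for on-site constraints. For a different recent approach to stability without a gap, aimed at symmetry breaking, see \cite{YL2}.

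Besides the strategy of \cite{DS}, we borrow band-limited time averages from \cite{BMNS}, the starting transformation from \cite{DFFR,BDL}, and the use of a dressed charge to control currents from \cite{BBDF}. The new ingredient is the iteration step, Lemma \ref{lem:step}.

\section{Setup and Result}

\textbf{Lattice system.} Let $\Lambda$ be a finite metric space whose closed balls satisfy $|B(x,r)|\leq c_0(1+r)^d$. Tori and finite subsets of $\mathbb Z^d$ are examples. Each site carries finitely many fermionic modes, a finite spin, or both. We write $\caA_Y$ for the operators supported in $Y\subset\Lambda$, and $Y^r$ for the set of sites within distance $r$ of $Y$. An operator is even if it commutes with the fermion parity. Even operators in $\caA_Y$ commute with $\caA_{\Lambda\setminus Y}$. The trace-preserving conditional expectation onto $\caA_Y$ is denoted by $\mathbb E_Y$. It is positive and contractive, so $\norm{O-\mathbb E_YO}$ is at most twice the distance from $O$ to $\caA_Y$.

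\medskip\noindent\textbf{Hamiltonian.} We consider
\[
H=H_0+\eps V,\qquad H_0=\sum_xh_x,\qquad V=\sum_{\operatorname{diam}X\leq r_0}V_X,\qquad \max_x\sum_{X\ni x}\norm{V_X}\leq1,
\]
where $h_x\in\caA_{\{x\}}$ and $V_X\in\caA_X$ are even and self-adjoint. Let $p_x\neq0$ be the projection onto the kernel of $h_x$, and let $q_x=1-p_x$. We assume $h_x\geq q_x$. The rank of $p_x$ is arbitrary. We put $p_X=\prod_{x\in X}p_x$, $P_0=p_\Lambda$ and $\caH_0=\operatorname{ran}P_0$.

\medskip\noindent\textbf{Charge and symmetries.} Let $Q=\sum_xQ_x$, where $Q_x\in\caA_{\{x\}}$ is even and self-adjoint, and
\[
[Q_x,h_x]=0,\qquad \pm Q_x\leq h_x,\qquad [Q,V_X]=0.
\]
In particular $Q_xp_x=0$. The choice $Q=0$ is allowed. We denote by $P_\mu(g)$ the spectral projection of $H-\mu Q$ onto energies at most $g$ above its lowest eigenvalue. A \emph{symmetry} is a unitary whose adjoint action maps $\caA_{\{x\}}$ onto $\caA_{\{\pi x\}}$, $h_x$ to $h_{\pi x}$ and $V_X$ to $V_{\pi X}$, for some isometry $\pi$ of $\Lambda$. The parity and the operators $\e^{\ii\theta Q}$ are symmetries.

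Fix an integer $n\geq2$. All constants may depend on $n$, $c_0$, $d$, $r_0$, and on bounds for $\norm{h_x}$ and the local dimension. They never depend on the volume or on $\eps$. The values of $C$ and $c$ may change from line to line.

\begin{theorem}[exact dressing]\label{thm:main}
There are $\eps_0,K>0$ such that for $0<\eps\leq\eps_0$ there is a unitary $W$, commuting with all symmetries, for which
\begin{equation}\label{eq:main}
q_x\,W^*P_\mu(1-|\mu|-K\eps)=0\qquad\text{for all }x\in\Lambda\text{ and }|\mu|\leq1-K\eps.
\end{equation}
Let $E_0$ be the ground state energy of $H$. Then $H$ and
\[
H_{\rm eff}:=P_0W^*HWP_0\big|_{\caH_0}
\]
have the same eigenvalues in $(-\infty,E_0+1-K\eps]$, with the same multiplicities, and $W$ maps the eigenvectors of $H_{\rm eff}$ for these eigenvalues to those of $H$.
\end{theorem}

\noindent\textbf{Locality.} The next theorem shows that $H_{\rm eff}$ is a short-range Hamiltonian on the reduced on-site spaces. Set $\beta=1/80$; we have not optimized this exponent.

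\begin{theorem}[locality and expansion]\label{thm:local}
Let $O\in\caA_Y$ with $\norm O\leq1$. Then $W^*OW$ and $WOW^*$ are within $C\eps|Y|$ of $O$, and within $C|Y|\e^{-r^\beta}$ of $\caA_{Y^r}$ for all $r\geq0$. Moreover,
\begin{equation}\label{eq:eff}
H_{\rm eff}=P_0\Bigl(\sum_{k=1}^n\eps^kD_k+\eps^{n+1}\sum_{x\in\Lambda}\sum_{r=0}^\infty\Psi_{x,r}\Bigr)P_0,
\end{equation}
where $\Psi_{x,r}\in\caA_{B(x,r)}$ is even and $\norm{\Psi_{x,r}}\leq C\e^{-r^\beta}$. The $D_k$ are the finite-range Schrieffer--Wolff coefficients of Lemma \ref{lem:SW}. In particular,
\[
P_0D_1P_0=P_0VP_0,\qquad P_0D_2P_0=-P_0V H_0^{-1}(1-P_0)VP_0 .
\]
\end{theorem}

If every $p_x$ has rank one, we recover the unique gapped ground state of \cite{DS} for self-adjoint perturbations, with weaker locality. In general we make no statement about the spectrum of $H_{\rm eff}$, and we need none.

\subsection{The Hubbard model}

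Let each site carry $f$ fermionic modes $c_{x\sigma}$, with total occupation $n_x$, and fix an integer filling $0<\nu<f$. Consider
\[
H_{\rm Hub}=\frac U2\sum_x(n_x-\nu)^2+\sum_{\operatorname{diam}X\leq r_0}T_X,\qquad \max_x\sum_{X\ni x}\norm{T_X}\leq t,
\]
where the $T_X\in\caA_X$ are self-adjoint and conserve the particle number. They may contain hopping with arbitrary phases, potentials, spin-orbit terms and further interactions. For $f=2$ and $\nu=1$, the first sum is $U\sum_xn_{x\uparrow}n_{x\downarrow}$ up to an affine function of the particle number. Let $E(N)$ be the lowest energy with $N$ particles, and let $N_0=\nu|\Lambda|$.

\begin{theorem}[Mott gap]\label{thm:mott}
There is a constant $C$ such that, if $U\geq Ct$, then
\[
E(N)\geq E(N_0)+\Bigl(\frac U2-Ct\Bigr)|N-N_0|\quad\text{for all }N,\qquad E(N_0\pm1)\leq E(N_0)+\frac U2+Ct .
\]
In particular, the charge gap is $U+O(t)$ uniformly in $\Lambda$, and the ground state density equals $\nu$ exactly for all chemical potentials of modulus less than $U/2-Ct$.
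\end{theorem}

\begin{proof}
Measure energies in units of $U/2$, so that $h_x=(n_x-\nu)^2$ and $\eps=2t/U$, and take $Q_x=n_x-\nu$. For $\mu=\pm(1-K\eps)$, the ground states of $H-\mu Q$ lie in $W\caH_0$ by \eqref{eq:main}. Since $W$ commutes with $Q$, and $Q$ vanishes on $\caH_0$, they have $N_0$ particles. Hence $E(N)-\mu(N-N_0)\geq E(N_0)$ for all $N$, which is the lower bound.

Let $\psi$ be a normalized ground state of $H$. It has $N_0$ particles, and $\norm{q_x\psi}\leq C\eps$ by the two theorems above. The operators $O_\sigma=c^*_{x\sigma}p_x$ satisfy $\sum_\sigma O_\sigma^*O_\sigma=(f-\nu)p_x$ and $[H,O_\sigma]=O_\sigma+O(\eps)$. Therefore $\sum_\sigma\norm{O_\sigma\psi}^2\geq1/2$ and
\[
\sum_\sigma\langle O_\sigma\psi,(H-E_0)O_\sigma\psi\rangle\leq\sum_\sigma\norm{O_\sigma\psi}^2+C\eps .
\]
This bounds $E(N_0+1)$. For $E(N_0-1)$, use $c_{x\sigma}p_x$.
\end{proof}

The upper bound also shows that the window in Theorem \ref{thm:main} is optimal up to the value of $K$.

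For the usual model, with $f=2$, $\nu=1$ and hopping $\sum_{x\neq y,\sigma}t_{xy}c^*_{x\sigma}c_{y\sigma}$, the space $\caH_0$ consists of one spin $\frac12$ per site. Equation \eqref{eq:eff} becomes, in the original units,
\[
H_{\rm eff}=\sum_{\{x,y\}}\frac{4|t_{xy}|^2}{U}\Bigl(\mathbf S_x\cdot\mathbf S_y-\frac14\Bigr)+\frac{t^3}{U^2}\,H',
\]
where $H'$ is a bounded spin interaction with stretched-exponential decay. The operator $H_{\rm eff}$ has the $SU(2)$ symmetry and the lattice symmetries of the hopping. Its spectrum equals that of $H_{\rm Hub}$ up to $U/2-Ct$ above the ground state.

\subsection{Insensitivity to a magnetic flux}

Kohn \cite{Kohn} characterized insulators by the insensitivity of their energy to twisted boundary conditions. With a spectral gap this property is known, see e.g.\ \cite{Wat}. It also holds in our setting.

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, let $\Gamma=\{x:1\leq x_1\leq L/2\}$, and put $Q_\Gamma=\sum_{x\in\Gamma}Q_x$. The slab $\Gamma$ has two boundaries. Define $H(\theta)$ by replacing $V_X$ with $\e^{\ii\theta Q_\Gamma}V_X\e^{-\ii\theta Q_\Gamma}$ whenever $X$ crosses the first boundary, which lies between $x_1=0$ and $x_1=1$.

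\begin{theorem}[Kohn's criterion]\label{thm:kohn}
Let $\eps\leq\eps_0$ and $L\geq C$. Every normalized eigenvector $\psi$ of $H(\theta)$ with energy at most $1-K\eps$ above the ground state satisfies
\[
|\langle\psi,\partial_\theta H(\theta)\psi\rangle|\leq C\e^{-L^\beta}.
\]
The ground state energy obeys $|E_0(\theta)-E_0(0)|\leq C|\theta|\e^{-L^\beta}$.
\end{theorem}

\section{The Proof\\ {\normalsize -- A Newton Scheme that Keeps the Frustration-Free Terms --}}

We construct $W$ as a product $\e^{A_0}\e^{A_1}\e^{A_2}\cdots$ with anti-self-adjoint $A_j$. The lemmata of this section are proved in Section \ref{sec:proofs}.

The first factor is the usual Schrieffer--Wolff transformation of order $m:=\max(100,4n+4)$. By a \emph{finite-range interaction} we mean a sum $\sum_XO_X$ of even $O_X\in\caA_X$, with $\operatorname{diam}X\leq C$ and $\norm{O_X}\leq C$.

\begin{lemma}\label{lem:SW}
There are finite-range interactions $S_k=-S_k^*$ and $D_k=D_k^*$, independent of $\eps$, such that for small $\eps$ and $A_0:=\sum_{k=1}^m\eps^kS_k$,
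\[
\e^{-A_0}H\e^{A_0}=H_0+\sum_{k=1}^m\eps^kD_k+\eps^{m+1}Z .
\]
Each term $D_{k,X}$ commutes with $p_X$, and $Z=\sum_{x,r}Z_{x,r}$ with even $Z_{x,r}\in\caA_{B(x,r)}$ of norm at most $C\e^{-r}$. The operator $A_0$ commutes with all symmetries, and each of its terms commutes with $Q$.
\end{lemma}

After this transformation, the constraint holds approximately on the whole window.

\begin{lemma}\label{lem:start}
There is a constant $K_1$ such that, for small $\eps$, all $x$ and $|\mu|\leq1-K_1\eps$,
\[
\norm{q_x\e^{-A_0}P_\mu(1-|\mu|-K_1\eps)}\leq\eps^m .
\]
\end{lemma}

To describe the later factors, fix the probability density
\[
w(u)={\rm const}\cdot\prod_{k\geq1}\Bigl(\frac{\sin a_ku}{a_ku}\Bigr)^2,\qquad a_k=ak^{-3/2},\qquad 2\sum_ka_k=1 .
\]
Its Fourier transform is supported in $[-1,1]$, it is bounded below on $[-1,1]$, and $w(u)\leq C\e^{-c|u|^{2/3}}$. Given an even self-adjoint operator $G$ and numbers $\eta>0$, $R\geq1$, $0<\delta\leq1$, define
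\begin{equation}\label{eq:bar}
\bar q_x=\int\eta\,w(\eta s)\,\e^{\ii sG}q_x\e^{-\ii sG}\,\dd s,\qquad b_x=\mathbb E_{B(x,R)}\,\bar q_x .
\end{equation}
Let $\Pi_x$ be the spectral projection of $b_x$ for the interval $[0,\delta^{9/5}]$, and set
\begin{equation}\label{eq:gen}
F_x=q_x\Bigl(\sum_{y\in B(x,2R)}q_y\Bigr)^{-1},\qquad A_x=F_x\Pi_x-\Pi_xF_x,\qquad A=\sum_xA_x ,
\end{equation}
with $F_x=0$ on the kernel of $q_x$. The denominator prevents a cluster of excitations from being counted more than once. Each $A_x$ is even, anti-self-adjoint and supported in $B(x,2R)$.

\begin{lemma}[iteration step]\label{lem:step}
Let $P(g)$ be the spectral projection of $G$ onto energies at most $g$ above its lowest eigenvalue, and let $M\geq\eta$. Suppose that for all $x$,
\[
\norm{q_xP(g)}\leq\delta,\qquad\norm{[G,q_x]}\leq M,\qquad\norm{\bar q_x-b_x}\leq\delta^{12}.
\]
Then, for all $x$,
\[
\norm{A_x}\leq C\Bigl(\frac M\eta\Bigr)^{1/3}\delta^{3/5},\qquad
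\norm{q_x\e^{-A}P(g-6\eta)}\leq CR^{2d}\Bigl(\frac M\eta\Bigr)^{2/3}\delta^{6/5}.
\]
\end{lemma}

It remains to verify the hypotheses at every step, which is a question of locality. We say that a unitary $\mathcal U$ has \emph{range $r$ with error $\tau$} if, for every $Y$ and every $O\in\caA_Y$ of norm at most one, both $\mathcal U^*O\,\mathcal U$ and $\mathcal UO\,\mathcal U^*$ are within $\tau|Y|$ of the unit ball of $\caA_{Y^r}$. A product of unitaries with ranges $r_i$ and errors $\tau_i$ then has
\begin{equation}\label{eq:compose}
\text{range }r=\sum_ir_i\quad\text{with error}\quad c_0(1+r)^d\sum_i\tau_i .
\end{equation}
We use the Lieb--Robinson bound in the following form, with $C_1=2\cdot3^dc_0$.

\begin{lemma}\label{lem:LR}
Consider a possibly time-dependent Hamiltonian $\sum_xG_x$ with even terms $G_x\in\caA_{B(x,\rho)}$ of norm at most $\gamma$, where $\rho\geq1$. For every $r\geq0$, its propagator over a time $T$ has range $r$ with error
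\[
\sum_{k>r/2\rho}\frac{(C_1\gamma\rho^dT)^k}{k!} .
\]
\end{lemma}

\subsection{Convergence of the iteration}

For $j\geq1$ put
\[
\delta_1=\eps^m,\qquad\delta_{j+1}=\delta_j^{11/10},\qquad\lambda_j=\log(1/\delta_j),\qquad R_j=\lambda_j^{70},\qquad\eta_j=\eps/j^2,
\]
and let $g_j=1-|\mu|-K_1\eps-6\sum_{i<j}\eta_i$. With $K=K_1+10$ we have $g_j\geq1-|\mu|-K\eps$. Starting from $W_1=\e^{A_0}$, define $A_j=\sum_xA_{j,x}$ by \eqref{eq:bar} and \eqref{eq:gen} with
\[
G=W_j^*HW_j,\qquad(\eta,R,\delta)=(\eta_j,R_j,\delta_j),
\]
and set $W_{j+1}=W_j\e^{A_j}$.

These definitions are covariant under symmetries. By induction, every $A_j$ commutes with all symmetries and every $A_{j,x}$ commutes with $Q$. As $Q$ also commutes with $q_x$, replacing $H$ by $H-\mu Q$ changes neither $\bar q_x$ nor $[G,q_x]$. The same $A_j$ therefore serves for all $\mu$.

We will show that for small $\eps$, all $j\geq1$, all $x$ and all $|\mu|\leq1-K\eps$,
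\begin{align}
\norm{q_xW_j^*P_\mu(g_j)}&\leq\delta_j,\label{eq:I}\\
C_1(2R_j)^d\norm{A_{j,x}}&\leq\delta_j^{1/2}.\label{eq:II}
\end{align}
The second bound controls the locality of the product.

\begin{lemma}\label{lem:prod}
Suppose that \eqref{eq:II} holds for the indices $1\leq i<j$, and let $\mathcal U=\e^{u_0A_0}\cdots\e^{u_{j-1}A_{j-1}}$ with $0\leq u_i\leq1$.
\begin{enumerate}
\item[(a)] For $\ell\geq1$, $\mathcal U$ has range $r=C\ell+8\ell\sum_{1\leq i<j}\lambda_i^{69}$ with error $Cj(1+r)^d\e^{-\ell}$.
\item[(b)] For $r\geq0$, $\mathcal U$ has range $r$ with error $C\exp(-cr^{1/70})$.
\end{enumerate}
The constants do not depend on $j$.
\end{lemma}

For $j=1$, \eqref{eq:I} is Lemma \ref{lem:start}. Assume \eqref{eq:I} for some $j$ and \eqref{eq:II} for all smaller indices. We apply Lemma \ref{lem:step} to $G=W_j^*(H-\mu Q)W_j$. Its first hypothesis is \eqref{eq:I}.

For the second hypothesis, use Lemma \ref{lem:prod}(b) and telescope the conditional expectations onto balls around $x$. This gives $W_jq_xW_j^*=\sum_{r\geq0}O_r$ with $O_r\in\caA_{B(x,r)}$ and $\norm{O_r}\leq C\exp(-cr^{1/70})$. Since $\norm{[H,O_r]}\leq C(1+r)^d\norm{O_r}$, we obtain
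\[
\norm{[G,q_x]}=\norm{[H,W_jq_xW_j^*]}\leq M
\]
with a constant $M\geq1$ that does not depend on $j$.

For the third hypothesis, put $\ell=20\lambda_j$. The times $|s|>\ell^2/\eta_j$ contribute at most $C\e^{-\ell}$ to \eqref{eq:bar}. For the other times, $\eps|s|\leq\ell^2j^2$. In the interaction picture with respect to $H_0$, the generator has finite range and strength $O(\eps)$, and $\e^{\ii sH_0}$ does not enlarge supports. Lemma \ref{lem:LR} and the inequality $\sum_{k>k_0}v^k/k!\leq\e^{\e v-k_0}$ show that $\e^{\ii sH}$ has range $C\ell^2j^2$ with error $\e^{-\ell}$. By Lemma \ref{lem:prod}(a) and \eqref{eq:compose}, the unitary $W_j^*\e^{\ii sH}W_j$ has range
\[
C\ell^2j^2+320\,\lambda_j\sum_{1\leq i<j}\lambda_i^{69}\;\leq\;C\lambda_j^4+\frac{320}{(11/10)^{69}-1}\,R_j\;\leq\;R_j
\]
with error $CjR_j^{2d}\e^{-\ell}$. Here we used $j\leq\lambda_j$ and $(11/10)^{69}>700$, and we took $\lambda_1$ large. Therefore
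\[
\norm{\bar q_x-b_x}\leq CjR_j^{2d}\delta_j^{20}\leq\delta_j^{12}.
\]

Lemma \ref{lem:step} thus applies. Because $m\geq100$, we have $1/\eps\leq\delta_j^{-1/100}$. If $\eps$ is small enough, then also $Mj^2\leq\delta_j^{-1/100}$ and $CR_j^{2d}\leq\delta_j^{-1/100}$, simultaneously for all $j$. In particular $M/\eta_j\leq\delta_j^{-1/50}$. The lemma now gives
\begin{align*}
C_1(2R_j)^d\norm{A_{j,x}}&\leq\delta_j^{3/5-1/150-1/100}\leq\delta_j^{1/2},\\
\norm{q_xW_{j+1}^*P_\mu(g_{j+1})}&\leq\delta_j^{6/5-2/150-1/100}\leq\delta_{j+1},
\end{align*}
which completes the induction.

By \eqref{eq:II}, $\sum_j\norm{A_j}<\infty$ in each finite volume, so $W=\lim_jW_j$ exists. It commutes with all symmetries, and \eqref{eq:main} is the limit of \eqref{eq:I}. For $\mu=0$, \eqref{eq:main} says that the spectral subspace $\mathcal L$ of $W^*HW$ for energies up to $E_0+1-K\eps$ is contained in $\caH_0$. Hence $H_{\rm eff}$ agrees with $W^*HW$ on $\mathcal L$. On $\caH_0\ominus\mathcal L$ its quadratic form is that of $W^*HW$, which exceeds $E_0+1-K\eps$ on unit vectors. This proves Theorem \ref{thm:main}.

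\subsection{Locality of the effective Hamiltonian}

The bound $C|Y|\e^{-r^\beta}$ in Theorem \ref{thm:local} is the limit of Lemma \ref{lem:prod}(b). Write $W=\e^{A_0}W'$. By \eqref{eq:II}, for $O\in\caA_Y$ of norm at most one,
\begin{equation}\label{eq:near}
\norm{[W',O]}\leq\sum_{j\geq1}\norm{[A_j,O]}\leq C|Y|\delta_1^{1/2}.
\end{equation}
Together with $\norm{[A_0,O]}\leq C\eps|Y|$, this gives the bound $C\eps|Y|$.

To obtain \eqref{eq:eff}, conjugate the expansion of Lemma \ref{lem:SW} by $W'$, which also satisfies Lemma \ref{lem:prod}(b). Let $O$ be a term of $H_0$ or of some $D_k$, located near $x$. Telescoping conditional expectations writes $W'^*OW'-O$ as a sum of even operators supported in the balls $B(x,r)$. By \eqref{eq:near} and Lemma \ref{lem:prod}(b), their norms are at most
\[
C\min\bigl(\delta_1^{1/2},\e^{-cr^{1/70}}\bigr)\leq C\delta_1^{1/4}\e^{-cr^{1/70}/2}\leq C\eps^{n+1}\e^{-r^\beta}.
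\]
The same telescoping, using only Lemma \ref{lem:prod}(b), shows that $W'^*ZW'$ is a sum of terms in the balls $B(x,r)$ with norms at most $C\e^{-r^\beta}$. The terms $\eps^kD_k$ with $k>n$ are also put in the remainder, and $P_0H_0P_0=0$. This proves \eqref{eq:eff}. The first two coefficients are computed in the proof of Lemma \ref{lem:SW}.

\subsection{Vanishing of the current}

We prove Theorem \ref{thm:kohn}. The Hamiltonian $H(\theta)$ satisfies our assumptions uniformly in $\theta$. Let $W$ be its dressing transformation, and let $\widetilde Q=WQ_\Gamma W^*$. Then $\widetilde Q\psi=0$ by \eqref{eq:main}. With $W_0=1$,
\[
\widetilde Q-Q_\Gamma=\sum_{j\geq0}\int_0^1W_j\e^{uA_j}[A_j,Q_\Gamma]\e^{-uA_j}W_j^*\,\dd u .
\]
Every term of $A_j$ commutes with $Q$. It contributes only if its support meets both $\Gamma$ and the complement of $\Gamma$.

By \eqref{eq:II}, the indices $j\geq1$ with $R_j>L/100$ contribute at most $C\exp(-cL^{1/70})$ in total. All other contributing terms lie within distance $L/20$ of one of the two boundaries. Applying Lemma \ref{lem:prod}(b) with $r=L/20$ gives
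\[
\widetilde Q-Q_\Gamma=J_1+J_2+O\bigl(\e^{-cL^{1/70}}\bigr),
\]
where $J_i$ is supported within distance $L/10$ of the $i$-th boundary.

Let $H_1$ be the sum of the terms of $H(\theta)$ supported within distance $L/5$ of the first boundary. Then $\norm{H_1}\leq CL^d$ and
\[
\partial_\theta H(\theta)=\ii[Q_\Gamma,H_1],\qquad[J_2,H_1]=0,\qquad[J_1,H_1]=[J_1,H(\theta)] .
\]
Both $[\widetilde Q,H_1]$ and $[J_1,H(\theta)]$ have zero expectation in $\psi$. This proves the first claim. The function $E_0(\theta)$ is continuous and piecewise analytic, and its derivative is the expectation of $\partial_\theta H(\theta)$ in a ground state. The second claim follows by integration.

\section{Proofs of the Lemmata}\label{sec:proofs}

\subsection*{Proof of Lemma \ref{lem:SW}}

This is the construction of \cite{DFFR,BDL}. The coefficient of $\eps^k$ in $\e^{-A_0}H\e^{A_0}$ has the form $[H_0,S_k]+\sum_XY_{k,X}$. Here the self-adjoint terms $Y_{k,X}$ are sums of nested commutators of terms of $H_0$, $V$ and $S_1,\dots,S_{k-1}$, and $X$ is the union of their supports. By induction they form a finite-range interaction. With $h_X=\sum_{x\in X}h_x\geq1-p_X$, set
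\begin{align*}
S_{k,X}&=p_XY_{k,X}(1-p_X)h_X^{-1}-h_X^{-1}(1-p_X)Y_{k,X}p_X,\\
D_{k,X}&=p_XY_{k,X}p_X+(1-p_X)Y_{k,X}(1-p_X).
\end{align*}
Then $[H_0,S_{k,X}]+Y_{k,X}=D_{k,X}$. The construction is covariant under symmetries.

For the remainder, expand the conjugate of each term of $H$ in nested commutators with the terms of $A_0$. The $i$-th commutator involves at most $Ci$ choices of a term, so the $k$-fold commutator divided by $k!$ is bounded by $(C\eps)^k$, even after summing the norms of all its monomials. It is supported within distance $Ck$ of the original term. For small $\eps$, the monomials of order greater than $m$ therefore sum to $\eps^{m+1}Z$, with $Z$ as stated.

Finally, $\sum_XY_{1,X}=V$ and $\sum_XY_{2,X}=[V,S_1]+\frac12[[H_0,S_1],S_1]$. Inserting $S_1P_0=-H_0^{-1}(1-P_0)VP_0$ gives the two formulas in Theorem \ref{thm:local}.

\subsection*{Proof of Lemma \ref{lem:start}}

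Let $G$ be $\e^{-A_0}(H-\mu Q)\e^{A_0}$ minus its lowest eigenvalue. Let $P$ be its spectral projection for $[0,g_1]$, where $g_1=1-|\mu|-K_1\eps$, and put $\delta=\max_x\norm{q_xP}$.

Fix $x$. In the on-site space, choose an orthonormal eigenbasis $|i\rangle$ of $h_x-\mu Q_x$ in the range of $q_x$, and a unit vector $|0\rangle$ in the range of $p_x$, all of definite parity. The eigenvalues satisfy $e_i\geq1-|\mu|$. The matrix units $O_i=|0\rangle\langle i|\in\caA_{\{x\}}$ obey $\sum_iO_i^*O_i=q_x$ and
\[
[G,O_i]=-e_iO_i+T_i,\qquad T_i=\sum_k\eps^k[D_k,O_i]+\eps^{m+1}[Z,O_i] .
\]
If $x\in X$, then $[D_{k,X},O_i]p_X=0$, because $D_{k,X}$ commutes with $p_X$ and $O_ip_X=0$. Since $\norm{(1-p_X)P}\leq|X|\delta$, it follows that $\norm{T_iP}\leq C(\eps\delta+\eps^{m+1})$.

The equation $(G+e_i)O_iP-O_iPG=T_iP$ gives
\[
O_iP=\int_0^\infty\e^{-s(G+e_i)}\,T_iP\,\e^{sG}\,\dd s,\qquad\text{so}\qquad\norm{O_iP}\leq\frac{\norm{T_iP}}{e_i-g_1}\leq\frac{C(\delta+\eps^m)}{K_1}.
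\]
Summing over $i$ and maximizing over $x$ yields $\delta\leq C'(\delta+\eps^m)/K_1$, with $C'$ independent of $K_1$. For $K_1=2C'$ we obtain $\delta\leq\eps^m$.

\subsection*{Proof of Lemma \ref{lem:step}}

Write $P=P(g-6\eta)$.

\medskip\noindent\emph{Low-energy states lie almost in the range of $\Pi_x$.} The projection $P(g)$ commutes with the time evolution, so $\norm{P(g)\bar q_xP(g)}\leq\delta^2$. By the Fourier support of $w$, the operator $\bar q_x$ changes the energy by at most $\eta$. Hence
\[
\bar q_x^{\,6}P=\bigl(P(g)\bar q_xP(g)\bigr)^6P,
\]
which has norm at most $\delta^{12}$. Both $\bar q_x$ and $b_x$ are positive contractions, so $\norm{b_x^6-\bar q_x^{\,6}}\leq6\delta^{12}$. Since $b_x>\delta^{9/5}$ on the range of $1-\Pi_x$, we get
\begin{equation}\label{eq:one}
\norm{(1-\Pi_x)P}\leq\delta^{-54/5}\norm{b_x^6P}\leq7\delta^{6/5}.
\end{equation}

\medskip\noindent\emph{The operator $q_x\Pi_x$ is small.} Let $\phi$ be a unit vector in the range of $\Pi_x$, and let $\xi=\norm{q_x\phi}\leq1$. Then $\langle\phi,\bar q_x\phi\rangle\leq2\delta^{9/5}$. On the other hand,
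\[
\norm{\e^{\ii sG}q_x\e^{-\ii sG}\phi}\geq\xi-M|s|\geq\xi/2\qquad\text{for }|s|\leq\xi/2M .
\]
For these $s$ we have $|\eta s|\leq1$, so $w(\eta s)\geq c$. As the conjugate of $q_x$ is a projection, \eqref{eq:bar} gives $\langle\phi,\bar q_x\phi\rangle\geq c\,\eta\xi^3/M$. Therefore
\begin{equation}\label{eq:two}
\norm{q_x\Pi_x}\leq\kappa:=C(M/\eta)^{1/3}\delta^{3/5}.
\end{equation}
Since $F_x=F_xq_x=q_xF_x$ and $\norm{F_x}\leq1$, we conclude that $\norm{A_x}\leq2\kappa$. This is the first claim.

\medskip\noindent\emph{Distant excitations are of higher order.} Put $\zeta=\kappa\delta+7\delta^{6/5}$. If $y$ and $z$ are more than $R$ apart, then $q_z$ commutes with $q_y\Pi_y$. By \eqref{eq:one} and \eqref{eq:two},
\begin{equation}\label{eq:three}
\norm{q_zq_yP}\leq\norm{q_y\Pi_yq_zP}+\norm{(1-\Pi_y)P}\leq\zeta .
\end{equation}

\medskip\noindent\emph{The first order cancels.} Fix $z$. Only the sites $x\in B(z,2R)$ contribute to $[A,q_z]$, and for these
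\[
[A_x,q_z]P+q_zF_xP=A_xq_zP+q_z(\Pi_xq_x)F_x(q_xP)+q_zF_x(1-\Pi_x)P .
\]
The right-hand side has norm at most $3\zeta$. Summing over $x$ gives
\[
\norm{(q_z+[A,q_z])P-\Xi P}\leq CR^d\zeta,\qquad\Xi:=q_z\Bigl(1-\sum_{x\in B(z,2R)}F_x\Bigr).
\]
The operator $\Xi$ is a function of the commuting projections $q_y$, and $\norm\Xi\leq CR^d$.

Consider a joint eigenvector on which $q_z=1$ and $q_y=0$ for all $y$ in the annulus $B(z,3R)\setminus B(z,R)$. Let $k\geq1$ be its number of excited sites in $B(z,R)$. For each such site $x$ we have $B(z,R)\subset B(x,2R)\subset B(z,3R)$, so $F_x=1/k$ on this vector. The other $F_x$ in the sum vanish on it. Thus $\Xi$ annihilates the vector. It follows that $\Xi^2\leq CR^{2d}\sum_yq_zq_y$, where $y$ runs over the annulus, and \eqref{eq:three} gives $\norm{\Xi P}\leq CR^{3d/2}\zeta$.

\medskip\noindent\emph{The remainder.} Since $\e^{uA}$ is unitary, Taylor's formula gives
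\[
\norm{\e^Aq_z\e^{-A}-q_z-[A,q_z]}\leq\tfrac12\norm{[A,[A,q_z]]}\leq CR^{2d}\kappa^2 .
\]
Altogether, $\norm{q_z\e^{-A}P}=\norm{\e^Aq_z\e^{-A}P}\leq CR^{2d}(\zeta+\kappa^2)$. Because $M\geq\eta$ and $\delta\leq1$, this is the second claim.

\subsection*{Proof of Lemma \ref{lem:LR}}

Approximate the evolution of $O\in\caA_Y$ by its evolution under those $G_x$ with $B(x,\rho)\subset Y^r$. By Duhamel's formula, the error is at most the time integral of the norms of the commutators of the omitted terms with this approximation. The Lieb--Robinson iteration \cite{LR} (see \cite{NSY} for fermions and time-dependent interactions) bounds it by
\[
\norm O\sum_{k\geq1}\frac{(2\gamma T)^k}{k!}\,\mathcal N_k .
\]
Here $\mathcal N_k$ counts the sequences of $k$ balls of radius $\rho$ in which the first meets $Y$, consecutive ones intersect, and the last is not contained in $Y^r$. We have $\mathcal N_k\leq|Y|(3^dc_0\rho^d)^k$, and $\mathcal N_k=0$ unless $2\rho k>r$. The inverse propagator is treated in the same way.

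\subsection*{Proof of Lemma \ref{lem:prod}}

For $i\geq1$, apply Lemma \ref{lem:LR} with $\rho=2R_i$ and use \eqref{eq:II}. It shows that $\e^{u_iA_i}$ has range $r$ with error $\sum_{k>r/4R_i}\delta_i^{k/2}/k!$. In particular, it has
\[
\text{range }8\ell\lambda_i^{69}\text{ with error }2\e^{-\ell},\qquad\text{and range }0\text{ with error }2\e^{-\lambda_i/2}.
\]
The factor $\e^{u_0A_0}$ has range $C\ell$ with error $2\e^{-\ell}$. Part (a) follows from the first option and \eqref{eq:compose}.

For (b), use the first option when $\lambda_i\leq2\ell$ and the second otherwise. The $\lambda_i$ grow geometrically, so the total range is at most $C\ell^{70}$ and the error is at most
\[
C\ell^{70d}\Bigl(\ell\,\e^{-\ell}+\sum_{\lambda_i>2\ell}\e^{-\lambda_i/2}\Bigr)\leq C\e^{-\ell/2}.
\]
For $r\geq C$, choose $\ell=(r/C)^{1/70}$. For smaller $r$ the claim is trivial.

\end{document}
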